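\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\EE}{\mathbb E}
\newcommand{\HD}{\dim_H}
\newcommand{\BD}{\overline{\dim}_B}
\newcommand{\DD}{\dim_D}
\newcommand{\LD}{\dim_L}
\newcommand{\WW}{\mathcal W}
\newcommand{\FF}{\mathcal F}

\begin{document}
\title[Planar self-affine sets with overlaps]{The Hausdorff and dynamical dimensions of planar self-affine sets with arbitrary overlaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

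\begin{abstract}
We prove that the Hausdorff dimension of every self-affine set in the plane is equal to its dynamical dimension. No separation, irreducibility, or genericity hypothesis is needed. Thus the dimension gap that Das and Simmons found for self-affine sets in $\R^3$ cannot occur in $\R^2$. If the linear parts are strongly irreducible, we also show that the box dimension exists and has the same value, again with arbitrary overlaps. The proofs extract homogeneous subsystems whose cylinders may cross one another in the plane, but become disjoint once their directions are recorded.
\end{abstract}
\maketitle

Let $\Lambda\subset\R^d$ be a self-affine set, that is, the limit set of a finite iterated function system (IFS) of invertible affine contractions. Every ergodic measure on the coding space projects to a measure on $\Lambda$, and the supremum of the Hausdorff dimensions of these projections is the \emph{dynamical dimension} $\DD$ of the system. One always has
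\[
\DD \leq \HD(\Lambda) \leq \BD(\Lambda).
\]
For self-similar sets the three numbers coincide, however badly the pieces overlap \cite{Falconer89,FengHu}. It was long expected that two parts of this statement would survive for self-affine sets: the first inequality should be an equality, and the box dimension should exist.

Both expectations fail in $\R^3$. Das and Simmons \cite{DasSimmons} constructed a self-affine sponge with $\DD<\HD(\Lambda)$, and Banaji \cite{Banaji} has just constructed one with no box dimension. Both problems are listed as open for planar self-affine sets in \cite[\S1.4]{Banaji}.

The positive results in the plane concern systems whose overlaps are under some control. The equality $\DD=\HD(\Lambda)$ holds for the carpets of Bedford \cite{Bedford}, McMullen \cite{McMullen}, Lalley and Gatzouras \cite{LalleyGatzouras}, and Bara\'nski \cite{Baranski}. It holds for certain overlapping carpets with a common linear part \cite[Theorem 2.15]{FengHu}, and for almost every choice of translations when the contractions are strong enough \cite{Kaenmaki}. For strongly irreducible systems, all three dimensions equal the affinity dimension under the strong open set condition, by work of B\'ar\'any, Hochman, and Rapaport \cite{BHR} and of Morris and Shmerkin \cite{MorrisShmerkin}. Hochman and Rapaport \cite{HR} weakened this condition to exponential separation. See \cite{LPZ} for recent work in higher dimensions. Without a separation hypothesis, the dimension formulas behind these results can fail.

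In this paper we settle the first problem for all planar self-affine sets, and the second for all strongly irreducible ones. We do not settle the second problem for the remaining systems. In place of a dimension formula we use the strategy of Das, Fishman, Simmons, and Urba\'nski \cite{DFSU}, who studied badly approximable points on a sponge by passing to a subsystem of long words with nearly equal contraction rates and uniformly large fibers. (For carpets, subsystems of this kind appear already in \cite{FJS}.) In \cite{DFSU} the subsystem is built from the typical words of a given invariant measure. Here no such measure is available, and we build the subsystem from the words that obstruct an efficient covering of $\Lambda$.

\section{Main results}

\begin{definition}
Let $E$ be a finite set, and let $\Phi=(\phi_a)_{a\in E}$ be a collection of invertible affine contractions of $\R^2$, with linear parts $M_a$. For a word $w=w_1\cdots w_n$ we write $\phi_w=\phi_{w_1}\circ\cdots\circ\phi_{w_n}$ and $M_w=M_{w_1}\cdots M_{w_n}$, and we denote the singular values of $M_w$ by $\lambda_1(w)\geq\lambda_2(w)$. The \emph{coding map} is
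\[
\pi(\omega)=\lim_{n\to\infty}\phi_{\omega|n}(0),\qquad \omega\in E^\N,
\]
and the \emph{limit set} is $\Lambda=\pi(E^\N)$. The sets $\phi_w(\Lambda)$ are called \emph{cylinders}. We say that $\Phi$ is \emph{strongly irreducible} if no nonempty finite set of lines through the origin is preserved by all of the matrices $M_a$.
\end{definition}

\begin{definition}
The Hausdorff dimension of a measure is the infimum of the Hausdorff dimensions of its sets of full measure. The \emph{dynamical dimension} of $\Phi$ is
\[
\DD(\Phi)=\sup_\mu\HD(\pi_*\mu),
\]
where $\mu$ ranges over the ergodic probability measures for the shift $\sigma$ on $E^\N$.
\end{definition}

Our main results are the following.

\begin{theorem}
\label{thm:main}
For every affine IFS $\Phi$ on $\R^2$, we have $\HD(\Lambda)=\DD(\Phi)$.
\end{theorem}

\begin{theorem}
\label{thm:box}
If $\Phi$ is strongly irreducible, then the box dimension of $\Lambda$ exists, and
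\[
\dim_B(\Lambda)=\HD(\Lambda)=\DD(\Phi).
\]
\end{theorem}

The conclusion of Theorem \ref{thm:box} is false without irreducibility, as the Bedford--McMullen carpets show.

The measures that we produce are of a special form. A finite set $F$ of nonempty words defines a \emph{subsystem} $(\phi_w)_{w\in F}$. Let $\nu_F$ be its self-affine measure with equal weights, and let
\[
\Delta=\sup_F\HD(\nu_F).
\]
Then $\Delta\leq\DD(\Phi)$. Indeed, let $P$ be the law of an infinite concatenation of independent uniformly distributed elements of $F$, so that $\pi_*P=\nu_F$. The tower over the Bernoulli shift $F^\N$ whose height is the length of the first word factors onto an ergodic measure $\mu$ on $E^\N$, and $P\ll\mu$. So both theorems are consequences of the next one.

\begin{theorem}
\label{thm:strong}
For every affine IFS $\Phi$ on $\R^2$, we have $\HD(\Lambda)\leq\Delta$. If $\Phi$ is strongly irreducible, then $\BD(\Lambda)\leq\Delta$.
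\end{theorem}

For self-similar sets one proves this by taking $F$ to be a maximal family of disjoint cylinders of a given size. This is useful because two round cylinders of the same size that meet are essentially the same set. Affine cylinders are long and thin, and two of them may cross while having almost nothing in common. We therefore ask for disjointness only after recording directions.

\begin{definition}
\label{def:tangential}
An invertible affine map $\psi$ with linear part $M$ acts on $\R^2\times\PP$, where $\PP$ is the space of lines through the origin, by the formula
\[
\widehat\psi(p,\theta)=(\psi(p),M\theta).
\]
An IFS $(\psi_a)$ is \emph{tangentially separated} if there is a nonempty compact set $\widehat K\subset\R^2\times\PP$ such that the sets $\widehat\psi_a(\widehat K)$ are pairwise disjoint subsets of $\widehat K$.
\end{definition}

\begin{example}
\label{ex:bush}
The maps $\psi_\pm(x,y)=(x/2,\;y/8\pm x/4)$ act on slopes by $m\mapsto m/4\pm1/2$. They send the slope interval $[-1,1]$ to disjoint subintervals, so they are tangentially separated. Their limit set is nevertheless a single point, and so some further nondegeneracy is needed to obtain any dimension from tangential separation.
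\end{example}

The proof runs as follows. Two cylinders of the same shape that share both a point and a direction do lie in essentially the same rectangle. Hence a maximal tangentially separated family controls covering numbers. Such a family is also exponentially separated, even if $\Phi$ has exact or superexponentially close overlaps. In the strongly irreducible case this allows us to apply the theorem of Hochman and Rapaport to the subsystem. In the reducible case we prune the family until it consists of columns of equal size, as in \cite{DFSU}. The cylinders in a column may still cross, and the main technical point is that these crossings cost no dimension (Proposition \ref{prop:columns}). We then cover $\Lambda$ using, for each point, the scales at which its column is fullest. This last step is a form of McMullen's argument in \cite{McMullen}.\\

{\bf Outline of the paper.} Section \ref{sec:known} collects the results on self-affine measures and entropy that we use. Section \ref{sec:columns} concerns tangentially separated systems. In Section \ref{sec:proof} we prove Theorem \ref{thm:strong}, and in Section \ref{sec:open} we list some open questions.

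\begin{convention}
Logarithms are to base $2$. We write $A\lesssim B$ or $A=O(B)$ if $A\leq CB$ for a constant $C$ independent of the scale and of the words under consideration, and $A\asymp B$ if $A\lesssim B\lesssim A$.
\end{convention}

\section{Self-affine measures and entropy}
\label{sec:known}

Let $\Psi=(\psi_a)$ be an affine IFS on $\R^2$ and let $\nu$ be its self-affine measure with equal weights. Let $h$ be the logarithm of the number of maps, and let $0<\chi_1\leq\chi_2$ be the Lyapunov exponents. The \emph{Lyapunov dimension} of $\nu$, truncated at $2$, is
\[
\LD(\nu)=\min\left\{2,\ \frac h{\chi_1},\ 1+\frac{h-\chi_1}{\chi_2}\right\}.
\]
The system $\Psi$ is \emph{exponentially separated} if there is $c>0$ such that $\|\psi_u-\psi_{u'}\|\geq c^n$ for all $n$ and all distinct words $u,u'$ of length $n$. Here $\|\cdot\|$ is any norm on the space of affine maps. We call $\Psi$ \emph{triangular} if its maps have the form
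\begin{equation}
\label{eq:triangular}
\psi_a(x,y)=(\alpha_ax+d_a,\ \beta_ay+c_ax+e_a).
\end{equation}

\begin{theorem}
\label{thm:known}
We have $\HD(\nu)=\LD(\nu)$ in each of the following cases.
\begin{itemize}
\item[(a)] \cite[Theorem 1.1]{HR} The system $\Psi$ is strongly irreducible and exponentially separated, its maps have no common fixed point, and they are not all similarities for a single inner product.
\item[(b)] \cite[Proposition 6.6]{BHR} The system $\Psi$ is triangular with $|\alpha_a|<|\beta_a|$ for all $a$, its linear parts are not simultaneously diagonalizable, and its first-level cylinders are pairwise disjoint.
\item[(c)] \cite[Theorem 1.7]{HR} The system $\Psi$ is triangular with $|\alpha_a|>|\beta_a|$ for all $a$, its linear parts are not simultaneously diagonalizable, and it is exponentially separated. Moreover, $\nu$ is not supported on a quadratic curve, and its projection to the $x$-axis has dimension $1$.
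\end{itemize}
\end{theorem}

The next statement is the Ledrappier--Young formula in the case that we need. It requires no separation.

\begin{theorem}[{\cite[Theorems 1.3 and 1.4]{Feng}; see also \cite{BaranyKaenmaki}}]
\label{thm:LY}
Suppose that $\Psi$ is triangular, with $|\alpha_a|=2^{-X}$ and $|\beta_a|=2^{-Y}$ for all $a$, where $X<Y$. Then $\nu$, its projection $\overline\nu$ to the $x$-axis, and almost all of its conditional measures $\nu_x$ on vertical lines are exact dimensional. The dimensions of $\overline\nu$ and $\nu_x$ are constants $p$ and $\zeta$ satisfying
\[
\HD(\nu)=p+\zeta,\qquad \zeta=\frac{h-pX-H(\omega_1\mid\pi(\omega))}{Y}.
\]
Here $\omega$ is a uniformly random sequence and $\pi$ is the coding map of $\Psi$.
\end{theorem}

For a real random variable $U$ and $t\geq0$, let $U_t$ be the dyadic interval of length $2^{-\lceil t\rceil}$ containing $U$. If $U$ has law $\theta$, we write $H_t(\theta)=H(U_t)$. A \emph{level $i$ component} of $\theta$ is the conditional law of $U$ given $U_i$, regarded as a random measure. We say that $\theta$ is \emph{$(\eta,m,N)$-porous} if, for $i$ chosen uniformly from $\{1,\ldots,N\}$, a random level $i$ component $\theta'$ satisfies $H_{i+m}(\theta')>(1-\eta)m$ with probability less than $\eta$.

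\begin{theorem}[Hochman \cite{Hochman}]
\label{thm:hochman}
\
\begin{itemize}
\item[(a)] Let $\overline\nu$ be a self-similar measure on $\R$ of dimension $p<1$, whose maps have a common ratio $\pm2^{-X}$. Let $d$ be the translation part of a random composition of $n$ of these maps. Then for each fixed $q\geq X$ we have $H(d_{qn})=pXn+o(n)$.
\item[(b)] For every $0<\eta<1/2$ and every sufficiently large $m$ there is $\delta>0$ such that the following holds for all sufficiently large $N$. If $\mu$ and $\theta$ are probability measures on $[0,1]$, if $\mu$ is $(\eta,m,N)$-porous, and if $H_N(\theta)\geq10\eta N$, then
\[
H_N(\mu*\theta)\geq H_N(\mu)+\delta N.
\]
\end{itemize}
\end{theorem}

Part (a) is \cite[Theorem 1.3]{Hochman}. Part (b) follows from the inverse theorem \cite[Theorem 2.7]{Hochman} with $\epsilon=\eta$. Indeed, if the conclusion fails, then at all but $\eta N$ levels, either most components of $\mu$ are almost uniform or most components of $\theta$ are almost atomic. By porosity the first alternative holds for at most $2\eta N$ levels. Averaging the entropies of the components of $\theta$ \cite[Lemma 3.4]{Hochman} then gives $H_N(\theta)\leq5\eta N+O(m)$.

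\section{Some results on tangentially separated systems}
\label{sec:columns}

\begin{lemma}
\label{lem:separation}
Every tangentially separated IFS is exponentially separated.
\end{lemma}
\begin{proof}
Fix $z\in\widehat K$, and let $u\neq u'$ be words of length $n$. The sets $\widehat\psi_a(\widehat K)$ are at positive distances from each other, and the maps $\widehat\psi_a^{-1}$ are Lipschitz. Removing the longest common prefix of $u$ and $u'$ therefore shows that the distance between $\widehat\psi_u(z)$ and $\widehat\psi_{u'}(z)$ is at least $C^{-n}$, for some constant $C$. This distance is also $\lesssim\|\psi_u-\psi_{u'}\|/\lambda_2(u)$, and $\lambda_2(u)$ is bounded below by a fixed exponential in $n$.
\end{proof}

\begin{definition}
\label{def:columns}
A \emph{column system} with $I$ columns of size $J$ is an IFS of the form
\[
\psi_{ij}(x,y)=(\alpha x+d_{ij},\ \beta y+c_{ij}x+e_{ij}),\qquad 1\leq i\leq I,\quad 1\leq j\leq J,
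\]
where $0<|\beta|<|\alpha|<1$, with the following two properties.
\begin{itemize}
\item It is tangentially separated, by means of a set $\widehat K$ containing no vertical direction.
\item If $i\neq i'$, then the cylinders of $\psi_{ij}$ and $\psi_{i'j'}$ have disjoint projections to the $x$-axis.
\end{itemize}
\end{definition}

The cylinders within a column may cross, and their horizontal positions $d_{ij}$ need not agree. Even so, the usual formula for a carpet with uniform fibers remains valid as a lower bound.

\begin{proposition}
\label{prop:columns}
Let $\nu$ be the equal weights measure of a column system with $I\geq2$ columns of size $J$, and write $|\alpha|=2^{-X}$ and $|\beta|=2^{-Y}$. Then
\[
\HD(\nu)\geq\frac{\log I}{X}+\min\left\{1,\frac{\log J}{Y}\right\}.
\]
\end{proposition}

The rest of this section is devoted to the proof. We use the notation of Theorem \ref{thm:LY}, so that $h=\log(IJ)$, and we write $\pi(\omega)=(x,y)$. After an affine change of the second coordinate we may assume that $y\in[0,1]$.

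A sufficiently short interval meets the projection of at most one column. Iterating this observation shows that every interval of length $r$ satisfies
\begin{equation}
\label{eq:frostman}
\overline\nu(\text{interval})\lesssim r^{\kappa},\qquad\text{where }\kappa=\frac{\log I}{X}>0.
\end{equation}
In particular $p\geq\kappa$. We will prove that
\begin{equation}
\label{eq:fiber}
\zeta\geq\min\left\{1,\frac{h-pX}{Y}\right\}.
\end{equation}
This implies the proposition, because $p+(h-pX)/Y$ is an increasing function of $p$ whose value at $p=\kappa$ is $(\log I)/X+(\log J)/Y$.

\begin{proof}[Proof of \eqref{eq:fiber} when $p=1$]
By Lemma \ref{lem:separation} and Theorem \ref{thm:known}(c), we may assume that the linear parts are simultaneously diagonalizable or that $\nu$ is supported on a quadratic curve. By Theorem \ref{thm:LY}, it suffices to show that in these cases $\pi(\omega)$ almost surely determines $\omega_1$.

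The maps of the system act on slopes as contractions. So there is a unique bounded function $m$ satisfying
\begin{equation}
\label{eq:slope}
m(\omega)=\frac{c_{\omega_1}+\beta\,m(\sigma\omega)}{\alpha}.
\end{equation}
The pair $(\pi(\omega),m(\omega))$ belongs to $\widehat\psi_{\omega_1}(\widehat K)$, and hence determines $\omega_1$. Every measurable solution of \eqref{eq:slope} that is finite almost everywhere agrees with $m$ almost everywhere, by Poincar\'e recurrence. It is therefore enough to find such a solution that depends only on $\pi(\omega)$.

In the diagonalizable case we take the slope of the common nonvertical eigenvector. In the other case we take the slope of the tangent to the curve at $\pi(\omega)$. It is defined and finite almost surely, since $\overline\nu$ has no atoms. It satisfies \eqref{eq:slope} because the limit set has no isolated points, so that this tangent is a limit of secants through points of the cylinder of $\omega_1$.
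\end{proof}

When $p<1$ we adapt Hochman's entropy growth argument \cite{Hochman} to the vertical fibers. First note that
\[
H(y_t\mid x)\leq H(y_t\mid x_T)\leq H(x_t,y_t)-H(x_t)\qquad(T\geq t).
\]
Theorem \ref{thm:LY} thus gives
\begin{equation}
\label{eq:conditional}
H(y_t\mid x)=\zeta t+o(t),\qquad H(y_t\mid x_T)=\zeta t+o(t)\ \text{ uniformly for }T\geq t.
\end{equation}

\begin{lemma}
\label{lem:porous}
Suppose that $0<\eta<(1-\zeta)/2$. If $m$ is large, and $N$ is large depending on $m$, then $\nu_x$ is $(\eta,m,N)$-porous with probability at least $1-\eta$.
\end{lemma}
\begin{proof}
Let $mG_i$ be the entropy of $y_{i+m}$ conditioned on the observed values of $x$ and $y_i$. Thus $G_i$ is a random variable, equal to the normalized entropy of a level $i$ component of $\nu_x$. By \eqref{eq:conditional} and telescoping,
\begin{equation}
\label{eq:mean}
\frac1N\sum_{i=1}^N\EE\,G_i\to\zeta\qquad(N\to\infty).
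\end{equation}

Fix $\epsilon>0$ and let $k=\lceil i/Y\rceil$. Given $x$ and $\omega|k$, the law of $y$ is the image of $\nu_{x^*}$ under a similarity whose ratio has modulus in $[2^{-i-Y},2^{-i}]$. Here $x^*$ is the first coordinate of $\pi(\sigma^k\omega)$, which has law $\overline\nu$. This conditional law meets at most two dyadic intervals of level $i$. So with probability at least $1-2\epsilon$, it gives mass at least $\epsilon$ to $y_i$. By exact dimensionality, if $m$ is large independently of $i$, then with probability at least $1-\epsilon$ it gives mass at most $2^{-(\zeta-\epsilon)m}$ to $y_{i+m}$.

Define $G_i'$ in the same way as $G_i$, but conditioning also on $\omega|k$. The previous paragraph shows that $\EE(\zeta-G_i')_+\leq5\epsilon$ for large $m$. Concavity of entropy gives $G_i\geq\EE(G_i'\mid x,y_i)$, and so $\EE(\zeta-G_i)_+\leq5\epsilon$ as well. By \eqref{eq:mean}, the average of $\EE(G_i-\zeta)_+$ over $i\leq N$ is at most $6\epsilon$ for large $N$. Since $1-\eta>\zeta+\eta$, the average probability that $G_i>1-\eta$ is at most $6\epsilon/\eta$. Now take $\epsilon<\eta^3/6$ and apply Markov's inequality.
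\end{proof}

\begin{proof}[Proof of \eqref{eq:fiber} when $p<1$]
Suppose to the contrary that $\zeta<1$ and that
\[
\gamma:=h-pX-\zeta Y>0.
\]
Fix a large constant $q>X+Y$, to be specified in Step 2, and let $n\to\infty$. Write $w=\omega|n$ and $(x',y')=\pi(\sigma^n\omega)$. Then $w$ is independent of $(x',y')$, and
\[
x=d_w+\alpha^nx',\qquad y=U+\beta^ny',\qquad\text{where }U=c_wx'+e_w.
\]
The coefficients $d_w,c_w,e_w$ of $\psi_w$ are bounded. Let $A=(d_w)_{qn}$, and let $\FF$ denote the pair $(A,x')$. By Theorem \ref{thm:hochman}(a), applied with $q$ and with $X$,
\begin{equation}
\label{eq:A}
H(A)=pXn+o(n),\qquad H(A\mid x_{qn})\leq H\big(A\mid(d_w)_{Xn}\big)+O(1)=o(n).
\end{equation}

\emph{Step 1. We have}
\begin{equation}
\label{eq:step1}
H(y_{qn}\mid\FF)\leq\zeta qn+o(n),\qquad H(U_{Yn}\mid\FF)=\zeta Yn+o(n).
\end{equation}
The pair $\FF$ determines $x_{qn}$ up to boundedly many choices, and $y_{Yn}$ and $U_{Yn}$ determine each other in the same sense. So both upper bounds follow from \eqref{eq:conditional}.

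For the lower bound, replace $x'$ in the definition of $U$ by the left endpoint of $x'_{Yn}$. This changes $U$ by $O(2^{-Yn})$. Since $w$ is independent of $x'$, it follows that
\[
H(U_{Yn}\mid\FF)=H(y_{Yn}\mid A,x'_{Yn})+O(1).
\]
As $q>X+Y$, the pair $(A,x_{qn})$ determines $x'_{Yn}$ up to boundedly many choices. Hence the right-hand side is at least
\[
H(y_{Yn}\mid A,x_{qn})-O(1)\geq H(y_{Yn}\mid x_{qn})-H(A\mid x_{qn})-O(1),
\]
which is $\zeta Yn-o(n)$ by \eqref{eq:conditional} and \eqref{eq:A}.

\emph{Step 2. If $q$ is large enough, then}
\begin{equation}
\label{eq:step2}
H(U_{qn}\mid\FF,U_{Yn})=\gamma n+o(n).
\end{equation}
By Lemma \ref{lem:separation} there is $q_0$ such that for distinct words of length $n$, the triples $(d_w,c_w,e_w)$ differ by at least $2^{-q_0n}$ in some coordinate. Take $q>q_0$, and consider two distinct words with the same value of $A$. Their pairs $(c_w,e_w)$ must then differ by at least $2^{-q_0n}$. So the points $x'$ in the support of $\overline\nu$ for which the two words give the same value of $U_{qn}$ lie in an interval of length $O(2^{-(q-q_0)n})$.

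There are at most $2^{2hn}$ pairs of words. Choose $q$ so that $\kappa(q-q_0)>2h$. Then by \eqref{eq:frostman}, with probability $1-o(1)$ the point $x'$ is such that $w\mapsto(A,U_{qn})$ is injective. Consequently
\[
H(U_{qn}\mid\FF)=H(w\mid A)+o(n)=(h-pX)n+o(n).
\]
Subtracting the second formula of \eqref{eq:step1} gives \eqref{eq:step2}.

\emph{Step 3.} Let $N=\lceil(q-Y)n\rceil$. Let $\theta$ be the conditional law of $\beta^{-n}U$ given $(\FF,U_{Yn})$, translated so as to be supported in $[0,1]$. Given the same information, $y'$ has law $\nu_{x'}$ and is independent of $U$. Thus
\[
H(y_{qn}\mid\FF,U_{Yn})=\EE\,H_N(\nu_{x'}*\theta)+O(1).
\]
By \eqref{eq:step2} we have $\EE\,H_N(\theta)=\gamma n+o(n)$, while always $H_N(\theta)\leq N+1$. So if $\eta>0$ is small enough, then for large $n$ we have $H_N(\theta)\geq10\eta N$ with probability at least $2\eta$. By Lemma \ref{lem:porous} and Theorem \ref{thm:hochman}(b), there is $\delta>0$ such that
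\[
H_N(\nu_{x'}*\theta)\geq H_N(\nu_{x'})+\delta N
\]
with probability at least $\eta$. In all cases $H_N(\nu_{x'}*\theta)\geq H_N(\nu_{x'})-O(1)$, by concavity. Hence
\[
H(y_{qn}\mid\FF,U_{Yn})\geq(\zeta+\eta\delta)N-o(n).
\]
Finally, $y_{qn}$ determines $U_{Yn}$ up to boundedly many choices, and so
\begin{align*}
H(y_{qn}\mid\FF)&\geq H(U_{Yn}\mid\FF)+H(y_{qn}\mid\FF,U_{Yn})-O(1)\\
&\geq\zeta qn+\eta\delta N-o(n).
\end{align*}
This contradicts \eqref{eq:step1}, and completes the proof of Proposition \ref{prop:columns}.
\end{proof}

\section{Proof of the main theorems}
\label{sec:proof}

We now prove Theorem \ref{thm:strong}. We may assume that $\Lambda$ is not a single point.

\subsection{Round cylinders}
Suppose that the words of $F$ have pairwise disjoint cylinders and satisfy $\lambda_2(w)\geq r$. Then distinct level $k$ cylinders of the subsystem are at distance $\gtrsim r^k$, so $\HD(\nu_F)\geq\log\#F/\log(1/r)$. In other words, $\#F\leq r^{-\Delta}$. Choosing a maximal such family gives the following.

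\begin{lemma}
\label{lem:round}
The union of the cylinders $\phi_w(\Lambda)$ with $r\leq\lambda_2(w)\leq\lambda_1(w)\leq R$ can be covered by $r^{-\Delta}$ balls of radius $O(R)$.
\end{lemma}

If the ratio $\lambda_1(w)/\lambda_2(w)$ is bounded over all words, this gives $\BD(\Lambda)\leq\Delta$. The same argument, carried out inside the line, gives $\BD(\Lambda)\leq\Delta$ if $\Lambda$ is contained in a line. From now on we assume that the ratio is unbounded and that $\Lambda$ is not contained in a line.

Let
\[
\Omega_0=\left\{\omega\in E^\N:\liminf_{n\to\infty}\frac1n\log\frac{\lambda_1(\omega|n)}{\lambda_2(\omega|n)}=0\right\}.
\]
For each $\epsilon>0$, every $\omega\in\Omega_0$ has infinitely many prefixes with $\lambda_2\geq\lambda_1^{1+\epsilon}$. Applying Lemma \ref{lem:round} with $R=2^{-k}$ and $r=(R/2)^{1+\epsilon}$ for all large $k$, we get $\HD(\pi(\Omega_0))\leq(1+\epsilon)\Delta$. Hence
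\begin{equation}
\label{eq:round}
\HD(\pi(\Omega_0))\leq\Delta.
\end{equation}

\subsection{The strongly irreducible case}
We first show how to extend long words so that they can be concatenated without cancellation. Constructions of this kind are standard; compare \cite{MorrisShmerkin}.

\begin{lemma}
\label{lem:connect}
Suppose that $\Phi$ is strongly irreducible. For each nonzero matrix $M_0$ there are a neighborhood $\mathcal U$ of $M_0$, a closed arc $\mathcal C\subset\PP$, and words $u_1,u_2,v_1,v_2$ with $\phi_{u_1}(\Lambda)\cap\phi_{u_2}(\Lambda)=\varnothing$, such that the following holds. For all invertible $M\in\mathcal U$, the matrices $T_i=M_{u_i}MM_{v_i}$ $(i=1,2)$ satisfy:
\begin{itemize}
\item[(i)] $T_i\mathcal C\subset\mathcal C$, and $\|T_ie\|\gtrsim1$ for all unit vectors $e$ with direction in $\mathcal C$;
\item[(ii)] each $T_i$ has real eigenvalues of different moduli, and $T_1$ and $T_2$ have no common eigenvector.
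\end{itemize}
\end{lemma}
\begin{proof}
Let $\mathcal R$ be the set of rank one matrices that are limits of scalar multiples of matrices $M_w$. It is nonempty because $\lambda_1/\lambda_2$ is unbounded, and it is closed under left and right multiplication by the matrices $M_a$. By strong irreducibility, its elements have infinitely many different images and infinitely many different kernels.

Choose words $p_1,p_2$ with disjoint cylinders. Choose $P_1,P_2\in\mathcal R$ such that the images $\theta_1,\theta_2$ of $M_{p_1}P_1,M_{p_2}P_2$ are distinct. Choose $Q_1,Q_2\in\mathcal R$ whose kernels $\theta_1',\theta_2'$ are distinct and lie in the same component of $\PP\setminus\{\theta_1,\theta_2\}$. By irreducibility, after multiplying $Q_i$ on the left and $P_i$ on the right by suitable matrices $M_w$, we may assume that
\[
R_i=M_{p_i}P_iM_0Q_i\neq0.
\]
Then $R_i$ has image $\theta_i$ and kernel $\theta_i'$. Let $\mathcal C$ be a closed arc that contains $\theta_1,\theta_2$ in its interior and misses $\theta_1',\theta_2'$. Properties (i) and (ii) hold for all pairs of invertible matrices close enough to $(R_1,R_2)$. It remains to approximate $P_i$ and $Q_i$ by multiples of matrices $M_w$, with $u_i$ beginning with $p_i$, and to take $\mathcal U$ small.
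\end{proof}

Cover the compact set of matrices of norm one by finitely many of these neighborhoods $\mathcal U$. Fix $0<s<\BD(\Lambda)$; if there is no such $s$, there is nothing to prove. Let $k=1$ if $s\leq1$, and $k=2$ if $s>1$. Write $N_r$ for the covering number by balls of radius $r$, and let $r\to0$ along a sequence with $N_r(\Lambda)\geq r^{-s}$.

The set $\Lambda$ is covered by cylinders with $\lambda_k(w)\asymp r$. Sort the corresponding words by the dyadic sizes of $\lambda_1(w)$ and $\lambda_2(w)$, and by a neighborhood $\mathcal U$ containing $M_w/\lambda_1(w)$. There are $O(\log^2(1/r))$ classes. So one class $\WW$, on which $\lambda_1\asymp L$ and $\lambda_2\asymp\rho$ say, satisfies
\begin{equation}
\label{eq:class}
N_r\Big(\bigcup_{w\in\WW}\phi_w(\Lambda)\Big)\geq r^{-s+o(1)}.
\end{equation}
Let $\mathcal C,u_i,v_i$ be given by Lemma \ref{lem:connect} for this class, and let $\widehat K=\Lambda\times\mathcal C$. Let $F\subset\WW$ be a maximal subset for which the sets $\widehat\phi_{wv_1}(\widehat K)$ are pairwise disjoint.

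\begin{claim}
\label{claim:rectangles}
The union in \eqref{eq:class} is covered by $\#F$ rectangles with sides $O(L)$ and $O(\rho)$.
\end{claim}
\begin{proof}
Let $w\in\WW$. By (i), every direction $\theta\in M_{wv_1}\mathcal C$ is spanned by a vector $M_we$ with $\|e\|=1$ and $\|M_we\|\gtrsim L$. Since $|\det M_w|\asymp L\rho$, the image under $M_w$ of any bounded vector has component $O(\rho)$ perpendicular to $\theta$. Thus $\phi_w(\Lambda)$ lies in an $O(L)\times O(\rho)$ rectangle whose long side is parallel to $\theta$. For the same reason, any two such directions make an angle $O(\rho/L)$.

By maximality, each $w\in\WW$ shares both a point of its cylinder and one of these directions with some $w'\in F$. Its cylinder therefore lies in a bounded enlargement of the rectangle of $w'$.
\end{proof}

Fix $w_0\in F$, and consider the subsystem given by
\[
G=\{u_1wv_1:w\in F\}\cup\{u_2w_0v_2\}.
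\]
It is tangentially separated by means of $\widehat K$, and hence exponentially separated. Its maps have no common fixed point, since $u_1$ and $u_2$ have disjoint cylinders. By (ii) it is not conformal. It is also strongly irreducible, because a finite invariant set of lines would consist of common eigendirections of $M_{u_1w_0v_1}$ and $M_{u_2w_0v_2}$. So Theorem \ref{thm:known}(a) gives $\Delta\geq\LD(\nu_G)$. By (i) and the multiplicativity of the determinant,
\[
h\geq\log\#F,\qquad\chi_1=\log(1/L)+O(1),\qquad\chi_2=\log(1/\rho)+O(1).
\]

If $k=1$, then $L\asymp r$, and Claim \ref{claim:rectangles} gives $\#F\geq r^{-s+o(1)}$. Thus $h/\chi_1\geq s-o(1)$. If $k=2$, then $\rho\asymp r$, and the claim gives $\#F\cdot L/\rho\geq r^{-s+o(1)}$. Thus $1+(h-\chi_1)/\chi_2\geq s-o(1)>1$. In both cases $\LD(\nu_G)\geq s-o(1)$. This proves that $\BD(\Lambda)\leq\Delta$ when $\Phi$ is strongly irreducible.

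\subsection{The remaining cases}
Now suppose that a finite set of lines is invariant. It has at most two elements, since otherwise the matrices $M_w$ would act on $\PP$ through a finite group and $\lambda_1/\lambda_2$ would be bounded. After a linear change of coordinates, one of the following holds:
\begin{itemize}
\item[(D)] every $M_a$ is diagonal or antidiagonal;
\item[(T)] $\Phi$ is triangular, and its linear parts are not simultaneously diagonalizable.
\end{itemize}

Call a word $w$ \emph{triangular} if $\phi_w$ has the form \eqref{eq:triangular}. For such a word we use the notation $\alpha_w,\beta_w,c_w,d_w$ for its coefficients, and set
\[
X(w)=-\log|\alpha_w|,\qquad Y(w)=-\log|\beta_w|.
\]
The \emph{type} of $w$ is the pair $(\alpha_w,\beta_w)$, and its \emph{slope} is $c_w/\alpha_w$. For long words, $X(w)$ and $Y(w)$ are comparable to the length of $w$. Since $\alpha_w$ and $\beta_w$ are monomials in finitely many fixed numbers, the number of types with $X\leq t$ or $Y\leq t$ is at most polynomial in $t$.

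For $\omega\in E^\N$ we define triangular words $\omega[n]$. If $\omega|n$ is triangular, then $\omega[n]=\omega|n$. Otherwise we are in case (D), and $\omega[n]$ is $\omega|n$ followed by a fixed letter with antidiagonal matrix. There is a fixed square $B\supset\Lambda$ such that $\pi(\omega)\in\phi_{\omega[n]}(B)$ for all $\omega$ and $n$. The sequences
\[
X_n=X(\omega[n]),\qquad Y_n=Y(\omega[n])
\]
have bounded increments. In case (D) all slopes vanish. In case (T), multiplying out the matrices gives
\begin{equation}
\label{eq:shear}
\left|\frac{c_{\omega|n}}{\alpha_{\omega|n}}\right|\lesssim\sum_{j=0}^{n-1}2^{X_j-Y_j}.
\end{equation}
Let
\[
\Omega_+=\Big\{\omega:\liminf_{n\to\infty}\frac{Y_n-X_n}{n}>0\Big\},\qquad
\Omega_-=\Big\{\omega:\sup_n(X_n-Y_n)=\infty\Big\}.
\]

\begin{proposition}
\label{prop:plus}
In both cases, $\HD(\pi(\Omega_+))\leq\Delta$.
\end{proposition}

\begin{proposition}
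\label{prop:minus}
In case \textup{(T)}, $\HD(\pi(\Omega_-))\leq\Delta$.
\end{proposition}

Together with \eqref{eq:round}, these propositions finish the proof of Theorem \ref{thm:strong}. In case (D), if $\omega\notin\Omega_0$ then $|Y_n-X_n|$ grows linearly, and so the sign of $Y_n-X_n$ is eventually constant. Thus $\omega$ belongs either to $\Omega_+$ or to the analogous set obtained by exchanging the two coordinates. In case (T), if $\omega\notin\Omega_-$ then \eqref{eq:shear} gives $\lambda_1(\omega|n)\lesssim n2^{-X_n}$, with a constant depending on $\omega$. Since $\lambda_1\lambda_2=2^{-X_n-Y_n}$, we get
\[
\log\frac{\lambda_1(\omega|n)}{\lambda_2(\omega|n)}\leq Y_n-X_n+O(\log n),
\]
and hence $\omega\in\Omega_0\cup\Omega_+$.

\begin{proof}[Proof of Proposition \ref{prop:plus}]
By \eqref{eq:shear}, for each $\omega\in\Omega_+$ the slopes of the words $\omega[n]$ are bounded. So it suffices to fix $K$ and consider the set $\Omega_K$ of those $\omega\in\Omega_+$ for which all of these slopes lie in $[-K,K]$. Implied constants may depend on $K$.

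Since $\Lambda$ is not contained in a vertical line, there are triangular words $p_1,p_2$ whose cylinders have disjoint projections to the $x$-axis. The words $u_1=p_1p_2$ and $u_2=p_2p_1$ have the same property, and they also have the same type. Choose $K'>\max\{1,|\beta_{u_1}/\alpha_{u_1}|\}$ so large that $M_{u_1}$ and $M_{u_2}$ send all slopes in $[-K-1,K+1]$ into $[-K',K']$. Identifying nonvertical directions with slopes, let
\[
\widehat K=\Lambda\times[-K',K'].
\]
Call a triangular word \emph{admissible} if its slope lies in $[-K,K]$ and $|\beta_w/\alpha_w|\leq1/K'$. If $w$ is admissible, then $\widehat\phi_{u_iw}(\widehat K)\subset\widehat K$ for $i=1,2$. If $\omega\in\Omega_K$, then $\omega[n]$ is admissible for all large $n$.

For each type $\tau=(\alpha,\beta)$, partition $\R$ into intervals of length $|\alpha|$. For each such interval $Q$, let $\WW(\tau,Q)$ be the set of admissible words of type $\tau$ with $d_w\in Q$. Let $N(\tau,Q)$ be the largest cardinality of a subset of $\WW(\tau,Q)$ for which the sets $\widehat\phi_w(\widehat K)$ are pairwise disjoint.

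\begin{claim}
\label{claim:lines}
The union of the sets $\phi_w(B)$, $w\in\WW(\tau,Q)$, lies within distance $O(|\beta|)$ of $N(\tau,Q)$ lines with slopes in $[-K,K]$.
\end{claim}
\begin{proof}
Let $\ell_w$ be the image of the $x$-axis under $\phi_w$. The set $\phi_w(B)$ lies within $O(|\beta|)$ of $\ell_w$, and its projection lies within $O(|\alpha|)$ of $Q$. Suppose that $\widehat\phi_w(\widehat K)$ meets $\widehat\phi_{w'}(\widehat K)$. Then $\ell_w$ and $\ell_{w'}$ pass within $O(|\beta|)$ of a common point of the two cylinders, and their slopes differ by $O(|\beta/\alpha|)$. So they stay within $O(|\beta|)$ of each other over the $O(|\alpha|)$-neighborhood of $Q$. Apply this with $w'$ ranging over a disjoint family of the largest cardinality.
\end{proof}

\begin{claim}
\label{claim:count}
Let $\tau$ be a type, with exponents $X$ and $Y$, and let $0\leq f\leq1$. Then
\[
\#\{Q:N(\tau,Q)\geq2^{fY}\}\lesssim2^{(\Delta-f)X}.
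\]
\end{claim}
\begin{proof}
We may assume that there is at least one such interval. Keeping a fixed proportion of them, we get $I\geq1$ intervals that are so far apart that cylinders belonging to different intervals have disjoint projections to the $x$-axis. From each interval select exactly $J=\lceil2^{fY}\rceil$ words for which the sets $\widehat\phi_w(\widehat K)$ are disjoint. As $w$ runs through the selected words, the maps $\phi_{u_1w}$ and $\phi_{u_2w}$ form a column system with $2I$ columns of size $J$. By Proposition \ref{prop:columns},
\[
\Delta\geq\frac{\log(2I)}{X+O(1)}+\frac{fY}{Y+O(1)}.
\]
Since $X\leq Y$, this gives $\log I\leq(\Delta-f)X+O(1)$.
\end{proof}

For $\omega\in\Omega_K$ and large $n$, let $\tau_n$ be the type of $\omega[n]$, let $Q_n$ be the corresponding interval containing $d_{\omega[n]}$, and let
\[
f_n(\omega)=\min\left\{1,\frac{\log N(\tau_n,Q_n)}{Y_n}\right\}\in[0,1].
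\]
Fix $\epsilon>0$. Given a multiple $f\in[0,1]$ of $\epsilon$ and an integer $n_0$, let $\Omega'$ be the set of $\omega\in\Omega_K$ such that
\begin{itemize}
\item for all $n\geq n_0$, the word $\omega[n]$ is admissible and $f_n(\omega)<f+\epsilon$;
\item $f_n(\omega)\geq f$ for infinitely many $n$.
\end{itemize}
These countably many sets cover $\Omega_K$. So it suffices to show that $\HD(\pi(\Omega'))\leq\Delta+2\epsilon$ for each of them.

\begin{claim}
\label{claim:strip}
For large $t$, the intersection of $\pi(\Omega')$ with any vertical strip of width $O(2^{-t})$ can be covered by $t^{O(1)}2^{(f+\epsilon)t}$ squares of side $2^{-t}$.
\end{claim}
\begin{proof}
This is trivial if $f+\epsilon>1$, so suppose that $f+\epsilon\leq1$. Let $\omega\in\Omega'$ be such that $\pi(\omega)$ lies in the strip, and choose $n\geq n_0$ with $Y_n=t+O(1)$. There are $t^{O(1)}$ possibilities for $\tau_n$. Given $\tau_n$, there are $O(1)$ possibilities for $Q_n$, because this interval has length $2^{-X_n}\gtrsim2^{-t}$ and lies within $O(2^{-X_n})$ of the base of the strip. Every pair that occurs satisfies $N(\tau_n,Q_n)\lesssim2^{(f+\epsilon)t}$. Now apply Claim \ref{claim:lines}, noting that the $O(2^{-t})$-neighborhood of a line of bounded slope meets the strip in $O(1)$ squares.
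\end{proof}

To each pair $(\tau,Q)$ with $N(\tau,Q)\geq2^{fY}$, associate the vertical strip over the $O(2^{-X})$-neighborhood of $Q$. Every point of $\pi(\Omega')$ lies in such strips with arbitrarily large $X$. Cover the part of $\pi(\Omega')$ in each strip by Claim \ref{claim:strip}, with $t=X$. By Claim \ref{claim:count}, the sum of the $(\Delta+2\epsilon)$th powers of the side lengths, over all types with $X\geq X_*$, is
\[
\lesssim\sum_{\tau:\,X\geq X_*}2^{(\Delta-f)X}\cdot X^{O(1)}2^{(f+\epsilon)X}\cdot2^{-(\Delta+2\epsilon)X}
=\sum_{\tau:\,X\geq X_*}X^{O(1)}2^{-\epsilon X}.
\]
The number of types grows polynomially, so this tends to zero as $X_*\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:minus}]
We may assume that $\Delta<2$ and that $\Omega_-\neq\varnothing$. Then some $M_a$ has distinct eigenvalues. Since the linear parts are not simultaneously diagonalizable, $M_a$ fails to commute with some $M_b$. The words $ab$ and $ba$ have the same type but different matrices.

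Fix a large constant $C_0$. Call a word $w$ a \emph{record} if $X(w)-Y(w)\geq C_0$ and no prefix of $w$ has a larger value of $X-Y$. Every $\omega\in\Omega_-$ has infinitely many prefixes that are records. By \eqref{eq:shear}, the cylinder of a record of length $n$ lies in an axis-parallel rectangle of width $O(2^{-X})$ and height $O(n2^{-Y})$.

Consider the records of a given length $n$ and a given type, and let $F$ be a maximal subfamily with disjoint cylinders. The cylinders of all of these records are covered by $\#F$ rectangles of the above dimensions. Fix $s>\Delta$. We claim that if $n$ is large, then
\begin{equation}
\label{eq:alternative}
\#F\leq2^{sY}\qquad\text{or}\qquad\#F\cdot2^{X-Y}\leq2^{sX}.
\end{equation}

This is clear if $\#F=1$. Otherwise, append either $ab$ or $ba$ to each word of $F$, choosing the suffixes so that at least two of the resulting matrices are different. The new words have disjoint cylinders and a common type $(\alpha,\beta)$, and $|\alpha|<|\beta|$ if $C_0$ is large enough. Their matrices are not simultaneously diagonalizable, since triangular matrices of this type with a common nonvertical eigenvector are equal. So Theorem \ref{thm:known}(b) applies, with
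\[
h=\log\#F,\qquad\chi_1=Y+O(1),\qquad\chi_2=X+O(1).
\]
The resulting Lyapunov dimension is at most $\Delta$, which is less than both $s$ and $2$. This gives \eqref{eq:alternative}.

In the first case of \eqref{eq:alternative}, our rectangles are covered by $O(n2^{sY})$ squares of side $2^{-Y}$. In the second case they are covered by $O(n2^{sX})$ squares of side $2^{-X}$. For any $s'>s$, the sum of the $s'$th powers of the side lengths is therefore exponentially small in $n$. Summing over the polynomially many types, and then over all large $n$, gives $\HD(\pi(\Omega_-))\leq s'$. Since $s'>s>\Delta$ were arbitrary, the proof is complete.
\end{proof}

\section{Open questions}
\label{sec:open}

By Theorem \ref{thm:box}, a planar self-affine set without a box dimension would have to fall under case (D) or case (T). Our argument for these cases covers each point at scales chosen for that point, so it gives no information about box dimension. What remains of \cite[Open Question 1.4]{Banaji} is the following.

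\begin{question}
Does the box dimension of a planar self-affine set exist when the linear parts preserve a line or a pair of lines?
\end{question}

The counterexamples in \cite{DasSimmons} and \cite{Banaji} both have diagonal linear parts.

\begin{question}
Let $d\geq3$, and suppose that the linear parts of an affine IFS on $\R^d$ generate a Zariski dense subgroup of $\mathrm{GL}_d(\R)$. Must its box, Hausdorff, and dynamical dimensions coincide, with no separation hypothesis?
\end{question}

The subsystems in \cite{DFSU} have nearly full lower Assouad dimension. For ours, whose cylinders may cross, we have only estimated the Hausdorff dimension.

\begin{question}
Does every planar self-affine set contain closed subsets whose lower Assouad dimensions come arbitrarily close to its Hausdorff dimension?
\end{question}

\end{document}
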